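\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\bf\Large On the classification of real $\vee$-systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the irreducible real $\vee$-systems in all dimensions $n\ge3$. In dimension 3 the list of Feigin and Veselov is complete. In higher dimensions the known examples have to be supplemented by a single one-parameter family in dimension 4. It follows that the hyperplane arrangement of any real $\vee$-system is hereditarily free.
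\end{abstract}

\section{Introduction}

This paper is about $\vee$-systems, the finite sets of covectors $\A$ for which $F=\sum_{\a\in\A}\a(x)^2\log\a(x)^2$ solves the generalized WDVV equations. They were discovered by Veselov \cite{V1}.

Let $V$ be a real vector space of dimension $n$, and let $\A$ be a finite spanning set of pairwise non-collinear covectors. We identify $V$ with $V^*$ by the canonical form $\sum\a(x)\a(y)$, so that $\sum\a\otimes\a=I$. Then $\A$ is a {\it $\vee$-system} if every plane $\Pi$ spanned by its elements is of one of two kinds. Either it contains just two elements and they are orthogonal (a {\it double} plane), or it contains at least three and
\begin{equation}\label{vee}
\sum_{\a\in\A\cap\Pi}\a\otimes\a=\nu_\Pi P_\Pi,
\end{equation}
where $P_\Pi$ is the orthogonal projector (a {\it multiple} plane). Systems are considered up to linear isomorphisms and signs of the covectors. A system is {\it irreducible} if it is not a union of two non-empty orthogonal parts.

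In dimension 2 there is no condition. The main examples in higher dimensions are Coxeter systems and the families \cite{CV}
$$
A_n(c)=\{\sqrt{c_ic_j}\,(e_i-e_j)\},\qquad
B_n(\g;c)=\{\sqrt{c_ic_j}\,(e_i\pm e_j),\ \sqrt{2c_i(c_i+\g)}\,e_i\}.
$$
Feigin and Veselov \cite{FV1,FV2} proved that subsystems and restrictions of $\vee$-systems are $\vee$-systems. They listed all the examples known in dimension 3, later catalogued in \cite{SV}, and posed the classification as the main open problem. We keep their notation. In particular, $(G,J)$ is the restriction of a Coxeter system $G$ along a parabolic subsystem $J$.

Much progress has been made recently. De Borbon, Panov and Veselov \cite{BPV} showed that the list in dimension 3 is complete up to 27 covectors, and among the known simplicial arrangements. De Borbon and Veselov \cite{BV} proved that in each dimension $n\ge3$ only finitely many arrangements come from irreducible systems, and that they are infinitesimally rigid. Panov \cite{P} proved that in dimension 3 such a system has at most 186 covectors. Here we solve the real classification problem.

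\begin{theorem}\label{t3}
Every irreducible real $\vee$-system in dimension $3$ is in the list of \cite{FV2,SV}. Thus it is a member of one of the families $A_3(c)$, $B_3(\g;c)$, $D_3(t,s)$, $F_3(t)$, $G_3(t)$, $(AB_4(t),A_1)_{1,2}$, or the system $H_3$, or a restriction of $E_6$, $E_7$, $E_8$ or $H_4$. In particular, it has at most $31$ covectors.
\end{theorem}

To state the result in higher dimensions, take covectors on $\R^4$ subject only to the relations $u_1+u_2+u_3=v_1+v_2+v_3=0$. For $t>0$ let $W_4(t)$ consist of the 15 covectors
\begin{equation}\label{W}
u_i+v_j\quad(1\le i,j\le3),\qquad \frac{t\,(u_i-u_j)}{\sqrt{t^2+1}},\quad \frac{v_i-v_j}{\sqrt{4t^2+1}}\quad(1\le i<j\le 3).
\end{equation}
For $t^2=1/2$ this is $(E_6,A_2)$. We have not found this family in the literature.

\begin{theorem}\label{tn}
The irreducible real $\vee$-systems in dimension $n\ge4$ are the real irreducible members of the families $A_n(c)$, $B_n(\g;c)$, $F_4(t)$, $AB_4(t)$, $W_4(t)$, the system $H_4$, and the systems $E_6,E_7,E_8$ together with their restrictions.
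\end{theorem}

The arrangements of all these systems are restrictions of Coxeter arrangements (see \cite{FV3} for the previously known ones), and these are hereditarily free \cite{OT}. Freeness is automatic in dimension at most 2 and is preserved by products. So the conjecture of \cite{FV3} holds in the real case.

\begin{cor}
The arrangement of any real $\vee$-system is hereditarily free.
\end{cor}

The proof finds an integral structure hidden in the $\vee$-conditions. In section 2 we deduce from the rigidity theorem of \cite{BV} that the real parts of the canonical coordinates are single-valued. In sections 3 and 4 we use this to compute a limit of the $\vee$-connection. The limit is a new realization of the same arrangement, whose planes are described by dissections of polygons. If only triangles occur, the realization is crystallographic. The other polygons are treated in sections 5 and 6, and higher dimensions in section 7. The final steps use the computer-assisted classification of crystallographic arrangements by Cuntz and Heckenberger \cite{CH1,CH2} and case-by-case results of \cite{BPV,SV}.

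Several of the tools are borrowed. The spectral cover and the Lyashko--Looijenga map come from Hertling's theory of $F$-manifolds \cite{H}, and Lemma \ref{cox} is an analogue of his characterization of Coxeter germs. The braid action used there is Dubrovin's action on Stokes matrices \cite{D}. Friezes of dissections are due to Conway and Coxeter \cite{CC} and to Holm and J{\o}rgensen \cite{HJ}, and the Stokes multipliers of section 3 go back to Sibuya \cite{S}.

\section{$\vee$-systems and the spectral cover}

We call the vectors $\pm\a$, $\a\in\A$, {\it roots} and put $a_\a=|\a|^2$. By (\ref{vee}), neighbouring root lines in a multiple plane make an acute angle. The chambers of the arrangement are simplicial \cite[Theorem 1.6]{BPV}. The inward roots of the walls of a chamber are its {\it simple roots}, and their pairwise products are non-positive.

By \cite{FV2} an irreducible subsystem is a $\vee$-system whose canonical form is proportional to the ambient one. The restriction $\A^\a$ to the hyperplane $\a^\perp$ is also a $\vee$-system, where collinear covectors are merged by adding their squares.

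\begin{lemma}\label{irr}
If $\A$ is irreducible and $n\ge3$, then $\A^\a$ is irreducible and $\a$ lies in at least two multiple planes.
\end{lemma}
\pf A splitting of $\A^\a$ divides $\A\setminus\{\a\}$ into two parts, such that any two roots from different parts span a double plane. So the parts are orthogonal, and the span of one of them does not contain $\a$. The roots of this part form double planes with $\a$, hence $\A$ is reducible. Next, if $\Pi$ were the only multiple plane through $\a$, applying $\sum\b\otimes\b=I$ to $\a$ would give $\nu_\Pi=1$. Then all other roots would be orthogonal to $\Pi$.\epf

Until the end of section 6 the system $\A$ is irreducible and $n=3$. Roots give lines in $\C P^2$, and planes give double and multiple {\it vertices} $p$. Consider the matrix-valued form
$$
\theta=\sum_{\a\in\A}\a\otimes\a\; d\log\a(x).
$$
It is closed, and the $\vee$-conditions say that $\theta\wedge\theta=0$. So the system
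\begin{equation}\label{KZ}
d\psi=\kappa\,\theta\psi
\end{equation}
is compatible for every $\kappa$. Since $\theta(v)x=v$, the operators $\theta(v)$ at a point $x$ form a three-dimensional commutative algebra with unit $\theta(x)=I$. At real points it is semisimple, because the operators are symmetric.

Let $X$ be the blow-up of $\C P^2$ at the multiple vertices. The proper transforms $L_\a$ of the lines and the exceptional curves $E_p$ form a normal crossing divisor $D$. Put $X^\circ=X\setminus D$, and let $L_\a^\circ$, $E_p^\circ$ be the components with the crossings removed.

We pull $\theta$ back to $X$ by local lifts $x$; another lift changes it by a scalar form. Its residue is $\a\otimes\a$ along $L_\a$ and $\nu_\Pi P_\Pi$ along $E_p$, where $\Pi=p^\perp$. The remaining part induces on $E_p$ the form $\theta$ of the plane system $\A\cap\Pi$. On $L_\a$ it preserves $\a$ and $\a^\perp$, and acts on $\a^\perp$ as the form $\theta$ of $\A^\a$. These descriptions show that $I$ and the values of $\theta$ on a frame of $T_X(-\log D)$ are independent at every point of $X$. They span a bundle of commutative algebras $\D\subset \operatorname{End}V\otimes\mathcal O_X$, with an exact sequence
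\begin{equation}\label{ext}
0\to\mathcal O_X\to\D\to T_X(-\log D)\to0 .
\end{equation}
The {\it spectral cover} $Y=\operatorname{Spec}\D$ is a flat reduced triple cover of $X$. The eigenvalues of $\theta$ on its sheets are closed forms $du_1,du_2,du_3$, which define one form $du$ on $Y$.

\begin{prop}\label{height}
The form $du$ has local continuous primitives $u$ on $Y$, with logarithmic singularities over $D$. They can be chosen so that the functions $\re u-\log|x|$ glue to a single-valued function.
\end{prop}
\pf Take a point of $Y$ and local equations $t_j=0$ of the components of $D$ below it. Each residue is a multiple of an idempotent, so it acts on the local factor of $\D$ by a scalar $r_j$. Hence $du-\sum r_j\,d\log t_j$ is holomorphic and maps the germ of $Y$ onto a Lagrange variety in $T^*X$. A germ of a Lagrange variety has a continuous generating function \cite[\S3.1]{H}, which gives the primitive. The numbers $r_j$ are real, so the functions $\re u-\log|x|$ differ by constants on overlaps and define a class in $H^1(Y,\R)$.

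The group $H^1(X,T_X(-\log D))$ is the space of first order deformations of the lines which preserve all the concurrences, modulo projective transformations. By \cite[Theorem 6.1]{BV} it vanishes for every irreducible real $\vee$-system. By (\ref{ext}) we get $H^1(Y,\mathcal O_Y)=H^1(X,\D)=0$. The exponential sequence embeds $H^1(Y,\Z)$ into this group. Therefore $H^1(Y,\R)=0$.\epf

We call $h=\re u$ the {\it height}. After averaging we may assume it to be invariant under complex conjugation. The differences of the heights of the three sheets are functions on $X^\circ$, and {\it the heights of two sheets agree wherever the sheets meet.}

\section{Plane $\vee$-systems and dissections of polygons}

Cut a convex polygon with vertices $1,\dots,k$ by non-crossing diagonals into {\it tiles}. The {\it frieze} of this dissection consists of vectors $\de_1,\dots,\de_k\in\R^2$ such that for each tile $j_1<\dots<j_m$
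$$
\det(\de_{j_r},\de_{j_s})=\frac{\sin((s-r)\pi/m)}{\sin(\pi/m)},\qquad r<s .
$$
Thus the vectors $\pm\de_{j_r}$ of a tile form an affine regular $2m$-gon. The frieze is built tile by tile and is unique up to $SL_2(\R)$. Put $\de_{j+k}=-\de_j$. Adding the relations in the tiles around $j$ gives
\begin{equation}\label{quid}
\de_{j-1}+\de_{j+1}=c_j\de_j,\qquad c_j=\sum_{\text{tiles at }j}2\cos(\pi/m).
\end{equation}
The {\it entries} $\det(\de_i,\de_j)$, $i<j$, are at least 1, and they are at least 2 unless $i,j$ belong to one tile. This follows from the Pl\"ucker relation by induction on the number of diagonals separating $i$ from $j$.

Now consider a plane system $\a_j=\sqrt{a_j}(\cos\phi_j,\sin\phi_j)$, where $0\le\phi_1<\dots<\phi_k<\pi$, $k\ge3$ and $\sum a_je^{2i\phi_j}=0$. Put $z=(x^1+ix^2)/(x^1-ix^2)$, $z_j=-e^{2i\phi_j}$ and $\psi_\pm=\psi^1\pm i\psi^2$. After removing the scalar factor $\prod\a_j(x)^{\kappa a_j/2}$, the system (\ref{KZ}) becomes
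\begin{equation}\label{plane}
\psi_+'=\kappa A\psi_-,\quad \psi_-'=\kappa B\psi_+,\qquad
A=-\frac12\sum\frac{a_jz_j}{z-z_j},\quad B=-\frac12\sum\frac{a_jz_j^{-1}}{z-z_j}.
\end{equation}
The eigenvalues of $\theta$ differ by $2\sqrt q$, where $q=AB\,dz^2$. We have $zB=-\frac12\sum a_j/(z-z_j)$ and $\overline{B(1/\bar z)}=-z^2A(z)$. By the Gauss--Lucas argument $B$ has $k-2$ zeros in the open unit disc, and $A$ has none in the closed disc. Hence $B/A$ is a Blaschke product of degree $k-2$.

We make the following assumption, which says that $q$ is a Strebel differential.

\smallskip
(S) {\it There is a continuous function $\eta$ on $\C P^1\setminus\{z_j\}$, symmetric in the unit circle and vanishing at the zeros of $q$, which is locally $|\re w|$ for a primitive $w$ of $\sqrt q$.}
\smallskip

By Proposition \ref{height} it holds for the systems $\A\cap\Pi$ on $E_p$ and $\A^\a$ on $L_\a$: take half the distance between the heights of the two relevant sheets.

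Let $\Gamma=\{\eta=0\}$. Off $\Gamma$ the function $\eta$ has no critical points, and its gradient flow leads to the poles. So the complement of $\Gamma$ consists of $k$ {\it faces}, which are discs around the points $z_j$. Along an arc of the unit circle between two poles the form $\sqrt q$ is real and non-zero, so the arc crosses $\Gamma$ once. Therefore the unit disc is cut by $\Gamma$ into $k$ half-faces $F_j$, and the part of $\Gamma$ inside it is a tree. This tree is dual to a {\it dissection of the $k$-gon}, whose $m$-gonal tiles correspond to the zeros of $q$ of order $m-2$ in the disc.

For $\kappa>0$ let $\psi_j$ be the solution of (\ref{plane}) in the disc which is $e^{-\kappa\eta}(\a_j/|\a_j|+o(1))$ as $z\to z_j$ along the arc following $z_j$.

\begin{prop}\label{wkb}
There is a finite set $T\subset\R$ with the following property. If $\kappa\to+\infty$ in such a way that $e^{i\kappa t}\to1$ for all $t\in T$, then $\psi_1,\psi_2$ are eventually independent, and the coordinates of $\psi_j$ in this basis tend to the coordinates of $\de_j$ in the basis $\de_1,\de_2$.
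\end{prop}
\pf Put $ds=A\,dz$. Then $y=\psi_+$ satisfies $y_{ss}=\kappa^2r^4y$, where $r^4=B/A$. In $F_j$ choose the branch $r_j$ with $r_j(z_j)=e^{-i\phi_j}$. Let $w_j=\int r_j^2\,ds$ be normalized by $\re w_j=-\eta$ and by being real on the arc following $z_j$.

We first show that
\begin{equation}\label{sign}
r_l=-i\,r_j\quad\text{on the common edge of $F_j$ and $F_l$, for } j<l.
\end{equation}
On the arc from $z_j$ to $z_{j+1}$ we have $r_{j+1}^2=-r_j^2$. So $\arg r_j$ changes along it by $\pi/2-(\phi_{j+1}-\phi_j)+\pi n_j$ with $n_j\in\Z$, where $\phi_{k+1}=\phi_1+\pi$. The argument of a Blaschke product increases, so $n_j\ge0$. The total change is $(k-2)\pi/2$, so all $n_j$ vanish. This proves (\ref{sign}) for $l=j+1$. Next, a turn around a vertex of $\Gamma$ with faces $j_1<\dots<j_m$ multiplies $r$ by $i^{m-2}$. Hence (\ref{sign}) for the pairs $(j_1,j_2),\dots,(j_{m-1},j_m)$ implies it for $(j_1,j_m)$, and we conclude by induction on $l-j$.

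Let $v$ be a vertex of $\Gamma$ on the boundary of $F_j$. Along the ray $w_j-w_j(v)<0$, which joins $v$ to $z_j$, the Liouville--Green error bound \cite[Chapter 6]{O} gives
$$
(\psi_j)_+=r_j^{-1}e^{\kappa w_j}\Bigl(1+O\bigl(\kappa^{-1}|w_j-w_j(v)|^{-1}\bigr)\Bigr)
$$
when $\kappa|w_j-w_j(v)|\ge1$. The numbers $w_j(v)$ are imaginary, and we take for $T$ the set of their imaginary parts.

Rescale $s-s(v)$ by a constant multiple of $\kappa^{2/m}$. The equation tends to $y''=\sigma^{m-2}y$. By the estimate, the solutions of the $m$ faces at $v$ tend, up to a common factor, to the solutions $y_1,\dots,y_m$ which decay in the $m$ consecutive sectors, with leading terms normalized according to (\ref{sign}). Comparing these terms we find $y_{l+1}=Sy_l$, where
$$
(Sy)(\sigma)=e^{i\pi/m}\,y(e^{-2\pi i/m}\sigma).
$$
The initial values at $\sigma=0$ show that $S$ has eigenvalues $e^{\pm i\pi/m}$ on the space of solutions. Thus $y_{l-1}+y_{l+1}=2\cos(\pi/m)y_l$. Also $y_1,y_2$ are independent, since $y_1$ grows in the second sector. These are the relations of a tile. Neighbouring tiles share a side, which is a basis for both, and the claim follows.\epf

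\section{Normalized roots in dimension 3}

Each multiple plane of $\A$ now has a dissection, whose vertices are its root lines.

\begin{theorem}\label{real}
There is an odd map $\a\mapsto\de_\a$ from the roots of $\A$ to $\R^3$ such that

{\rm (i)} the vectors $\de_\a$ have the same oriented matroid as the roots;

{\rm (ii)} in each multiple plane they form the frieze of its dissection;

{\rm (iii)} the simple roots of each chamber go to a triple with determinant $\pm1$;

{\rm (iv)} the determinant of any three of them is zero or has modulus at least $1$.
\end{theorem}
\pf By Dirichlet's theorem we can let $\kappa\to+\infty$ along a sequence to which Proposition \ref{wkb} applies for all multiple planes and all restrictions, and for which $e^{i\pi\kappa a_\a/2}\to1$ for all $\a$.

Let $\a$ be a simple root of a chamber $C$. The exponents of (\ref{KZ}) along its wall are $0,0,\kappa a_\a$, so the solutions vanishing on the wall form a line. Their leading coefficient is a multiple of $\a$, and along the wall it obeys the scalar equation given by the corresponding eigenvalue of $\theta$. So there is a unique solution with
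$$
\psi_{C,\a}=e^{\kappa h}\bigl(\a/|\a|+o(1)\bigr)
$$
at the wall, where $h$ is taken on the sheet with residue $a_\a$.

Let $p$ be a multiple vertex of $C$, let $\Pi=p^\perp$, and let $\rho=0$ be a local equation of $E_p$. The solutions of order $\rho^{\kappa\nu_\Pi}$ form a two-dimensional space. Taking the leading coefficient identifies it with the solution space of the plane system $\A\cap\Pi$. This space contains $\psi_{C,\a}$ for $\a\in\Pi$. Indeed, at $L_\a\cap E_p$ the exponents $(\kappa a_\a,\kappa\nu_\Pi)$ are the largest ones in both variables, so the Frobenius series with these exponents exists. The mean height of the two sheets with residue $\nu_\Pi$ accounts for the scalar factor removed in (\ref{plane}), and their difference gives $\eta$. So for all chambers around $p$ the solutions $\psi_{C,\a}$, $\a\in\Pi$, correspond to $\pm\psi_j$, up to a common factor and phases tending to 1.

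At a double vertex, with simple roots $\a,\b$, the function $\psi_{C,\b}/\b(x)^{\kappa a_\b}$ is holomorphic, because $(\a,\b)=0$. Hence $\psi_{C,\b}$ continues across the wall $\a$ to the corresponding solution of the next chamber.

The three solutions of a chamber with simple roots $\a,\b,\g$ form a basis for large $\kappa$. To see this, note that the value of a solution on the wall $\a$ solves the system of $\A^\a$, and vanishes only for multiples of $\psi_{C,\a}$. By the above, $\psi_{C,\b}$ and $\psi_{C,\g}$ are not such multiples, and their values vanish at the two ends of the wall respectively. So these values are independent by Proposition \ref{wkb} for $\A^\a$.

Now pass to the adjacent chamber, going around the wall $\a$ through the complex domain. By Proposition \ref{wkb} and (\ref{quid}), the transition between the two bases tends to
\begin{equation}\label{cross}
(\de_\a,\de_\b,\de_\g)\mapsto(-\de_\a,\ \de_\b+c\,\de_\a,\ \de_\g+c'\de_\a).
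\end{equation}
Here $c$ and $c'$ are the numbers (\ref{quid}) of $\a$ in the planes $\langle\a,\b\rangle$ and $\langle\a,\g\rangle$, taken to be zero for a double plane. The limit is real, so it is the same for the two conjugate detours.

The two ways half round a vertex, with detours on the same side of each line, are homotopic in the complex complement. Hence the product of the limits (\ref{cross}) around any vertex is the identity. Since the sphere is simply connected, we can attach to each chamber a basis of $\R^3$ so that (\ref{cross}) holds for every wall. By (\ref{quid}) these vectors form a frieze around each multiple vertex. As $\de_{j+k}=-\de_j$, the vector attached to a wall does not change when we move along its line past a vertex. So it depends only on the root. This gives the map, with properties (ii) and (iii).

We claim that if $\a>0$ on $C$, then the coordinates of $\de_\a$ in the basis of $C$ lie in the semiring $\{0\}\cup[1,\infty)$. As for Coxeter groups, we use induction on the number of lines separating $C$ from a chamber $C_0$ with simple root $\a$. If $C_0\ne C$, let $\b\ne\a$ be a wall of $C_0$ separating it from $C$, and let $p$ be the vertex of $C_0$ on $\a$ and $\b$. Let $C_1$ be the chamber at $p$ which lies on the same side as $C$ of all lines through $p$. It is closer to $C$ than $C_0$ is. By (ii), $\de_\a$ is a combination of the vectors of the two walls of $C_1$ through $p$, with coefficients in the semiring. The induction hypothesis applies to both of them, and the claim follows.

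So the cone defined by the basis of $C$ is a chamber of the new arrangement, with the same sign vector as $C$. These cones are closed under adjacency, hence they are all the chambers. This proves (i). Finally, compute a non-zero determinant in the basis of a chamber at the vertex of its first two vectors. It is a frieze entry times a coordinate of the third vector, which proves (iv).\epf

From now on we identify roots with their images and put $R=\{\de_\a\}$. A tile is identified with its set $P\subset R$ of $2m$ vectors. The {\it level} of a root with respect to $P$ is its determinant with a fixed side of $P$.

\section{The caustic and Coxeter subsystems}

Order the heights over a point of $X^\circ$ as $h_1\le h_2\le h_3$. The function $h_3-h_1$ is proper, as one sees from the residues of $\theta$. Its zero set $\Sigma$ is compact.

By (\ref{ext}) the idempotent $e_j$ of a sheet which does not meet the other two gives a logarithmic vector field on $X$. Its flow changes $u_j$ with unit speed relative to the other two primitives, and preserves their difference. We use two such flows.

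{\it Where $h_1<h_2$,} follow $-e_1$. The difference $h_3-h_2$ stays constant, so the trajectory remains in a compact set on which the field is holomorphic and which meets $D$ only in the curves $L_\a^\circ$. Near $L^\circ_\a=\{t=0\}$ we have $e_1=t\,\xi$ with $\xi$ transversal, and $-e_1$ is attracting. So the trajectory converges to a point of some $L_\a^\circ$. The root $\pm\de_\a$ is locally constant, and we call it the {\it label} of the lowest sheet.

{\it Where $h_2<h_3$,} follow $e_3$. In the same way the trajectory converges to a double vertex or to a point of some $E_p^\circ$. In the second case the limit map $\pi$ is a holomorphic submersion, with
\begin{equation}\label{pi}
(du_1-du_2)^2=4\pi^*q,\qquad h_2-h_1=2\eta\circ\pi .
\end{equation}
If $\pi(x)$ lies in the face of $\a$, then the label of $x$ is $\pm\de_\a$. Indeed, the label is constant along the trajectory and in a neighbourhood of the face. The map $\pi$ is also defined near any point of $\Sigma$ where two sheets meet and the third is separate.

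The {\it caustic} is the curve in $X^\circ$ given by the discriminant of $\D$. Let $K_m$ be the union of its components of multiplicity $m-2$. By (\ref{pi}), wherever $\pi$ is defined the curve $K_m$ consists of the fibres over the zeros of $q$ which correspond to $m$-gonal tiles.

Combining $e_1$ and $-e_3$ by a partition of unity, we get a flow on $X^\circ\setminus\Sigma$ which decreases $h_3-h_1$ with unit speed. It preserves each $K_m$ and can be chosen to preserve each real chamber. So the compact sets $\{h_3-h_1\le\varepsilon\}$ are retracts of $X^\circ$. It follows that $\Sigma$ is connected and meets every real chamber. Likewise $K\cap\Sigma$ is non-empty and connected for each connected component $K$ of $K_m$.

At a point of $\Sigma$ off the caustic all three sheets have labels, obtained by lowering the given sheet slightly. They are locally constant. We now study how they change.

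Fix $z\in\Sigma$ and take the primitives $u$ vanishing on the fibre of $Y$ over $z$. They define a holomorphic germ $\Lambda$ at $z$, with values in the space $\C^2$ of unordered triples modulo translations.

This germ is finite. Otherwise $u_1=u_2=u_3$ along a curve. This curve lies in the caustic, since elsewhere the differences of the $u_j$ are coordinates. The forms $du_j$ then coincide along a whole irreducible component of the caustic, so this component lies in $\Sigma$. But its closure has to meet $D$.

Thus $\Lambda$ is a finite connected covering over the triples of distinct points. We call {\it cells} the components of the preimage of the set $u_j=i\varphi_j$, $\varphi_1<\varphi_2<\varphi_3$. They lie in $\Sigma$, and the braid group on three strands permutes them transitively. Each cell has an ordered triple of labels $T=(\de_1,\de_2,\de_3)$, for which we choose arbitrary signs.

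The generator $\sigma_1$ is a half-turn of $u_1,u_2$ with $\re u_1<\re u_2$. We perform it near a point $x$ of the boundary ray $\varphi_1=\varphi_2$ of the cell. The third label does not change. If $x$ is not on the caustic, the first two labels are transposed. If $x\in K_m$, then by (\ref{pi}) the two cells project to consecutive edges of $\Gamma$ at the vertex $\pi(x)$. So $\de_1,\de_2$ is a side of an $m$-gonal tile, and it is replaced by the other side containing $\de_1$. The same applies to $\sigma_2$, and we obtain
\begin{equation}\label{moves}
\sigma_1T=(\de_2+s_{12}\de_1,\ \de_1,\ \de_3),\qquad \sigma_2T=(\de_1,\ \de_3+s_{23}\de_2,\ \de_2).
\end{equation}
Here each $|s_{j,j+1}(T)|$ has the form $2\cos(\pi/m)$, with $m=2$ for a transposition. Repeating the move continues the rotation in the same tile, so $s_{j,j+1}(\sigma_jT)=-s_{j,j+1}(T)$.

\begin{lemma}\label{unimod}
Every triple of labels has determinant $\pm1$.
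\end{lemma}
\pf By (\ref{moves}) the modulus of the determinant is the same for all cells at $z$. So it defines a locally constant function on the connected set $\Sigma$. At a point of $\Sigma$ in a real chamber the three flows are real and lead to walls of this chamber. The walls are distinct, since over the chamber each wall belongs to just one sheet. Now apply Theorem \ref{real}(iii).\epf

\begin{lemma}\label{cox}
The labels at $z$ form a Coxeter root system $\Phi_z\subset R$, with all roots of equal length, of type $A_3$, $B_3$, $H_3$ or $I_2(m)\times A_1$. The moves {\rm(\ref{moves})} are given by its reflections, and one of the triples is a simple system.
\end{lemma}
\pf Put $s_{13}(T)=s_{23}(\sigma_1T)$. Comparing coefficients in $\sigma_1\sigma_2\sigma_1T=\sigma_2\sigma_1\sigma_2T$ gives
$$
s_{12}(\sigma_2\sigma_1T)=s_{23},\qquad s_{23}(\sigma_1\sigma_2T)=s_{12},\qquad s_{12}(\sigma_2T)=s_{13}+s_{12}s_{23},
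$$
where the right-hand sides are taken at $T$. Applying the last identity to $\sigma_1T$, we find how the moves act on $(s_{12},s_{13},s_{23})$:
$$
\sigma_1:\ (-s_{12},\ s_{23}+s_{12}s_{13},\ s_{13}),\qquad \sigma_2:\ (s_{13}+s_{12}s_{23},\ s_{12},\ -s_{23}).
$$
This says that the form with $\langle\de_i,\de_i\rangle=2$, $\langle\de_i,\de_j\rangle=-s_{ij}$ is the same for all triples, and that the moves are reflections. All the numbers $|s_{ij}|$ lie in $\{0\}\cup[1,2)$.

Take a triple with the least sum of the $|s_{ij}|$. If $x,y,s$ are its three numbers in any order, then one of $\sigma_1,\sigma_2,\sigma_2^{-1}$ replaces $s$ by $s+xy$ and preserves $|x|,|y|$. Suppose that all three are non-zero and $|s|$ is the largest. Since $|s+xy|<2$, the numbers $s$ and $xy$ have opposite signs. Since $|xy|<2|s|$, the sum decreases, which is impossible. So one of the numbers vanishes.

If two of them vanish, we have the simple roots of $I_2(m)\times A_1$. Otherwise use $\sigma_2\sigma_1$, which permutes the $|s_{ij}|$ cyclically, to make $|s_{12}|=2\cos(\pi/m)$ the largest. Let $y$ be the other non-zero number. The powers of $\sigma_1$ bring every root of the tile to the second place, so $|y|\sin(l\pi/m)/\sin(\pi/m)<2$ for all $l$. Hence $|y|=1$ and $m\le5$, and up to signs we have the simple roots of $A_3$, $B_3$ or $H_3$. Finally, every root of a finite Coxeter group occurs in the braid orbit of a simple system \cite[\S1]{B}.\epf

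Let $K$ be a connected component of $K_m$, where $m\ge4$. Near a point $z\in K\cap\Sigma$ the set $K\cap\Sigma$ consists of $z$ and some boundary rays of cells. Each of these rays has a {\it marked pair} $(P,\g)$, formed by its $m$-gonal tile $P\subset\Phi_z$ and the remaining label $\g\in\Phi_z$. By Lemma \ref{unimod} we can take $\g$ of level 1. We call $z$ {\it special} if $\Phi_z$ is irreducible. Special points are isolated, and at any other point all the rays have the same pair.

The closure of $K$ meets $D$ in two ways. It may cross some $E_p$, transversally, at a zero of $q$, and then we say that the corresponding tile {\it belongs to $K$}. It may meet some $L_\g^\circ$, and then we say that $\g$ {\it belongs to $K$}.

The tiles and roots belonging to $K$ are exactly those occurring in its marked pairs. In one direction, follow the flows from a ray. In the other, follow them backwards to a neighbourhood of a point $z\in\Sigma$. There $K$ lies over $u_1=u_2$, and we reach a ray by turning $u_3-u_1$ to the imaginary axis, which does not change the tile or the label in question.

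Let $2F$ be the degree of the plane curve $K\cup\overline K$, where the bar is complex conjugation. Let $f_p$ be the number of tiles at $p$ belonging to $K$. Each tile gives two conjugate zeros of $q$, so the curve has multiplicity $2f_p$ at $p$. Intersecting its proper transform with $L_\a$, we get
\begin{equation}\label{deg}
F\ge\sum_{p\in\a}f_p,\quad\text{with equality exactly when $\a$ does not belong to $K$.}
\end{equation}

\begin{prop}\label{family}
We have $m=4$ or $m=5$. The systems $\Phi_z$ at the special points of $K$ have type $B_3$ or $H_3$ respectively, and they contain all tiles and roots belonging to $K$. Any two of them are joined by a chain in which consecutive systems have a common marked pair. Moreover, $F>f_p$ for all $p$ if $m=4$, and $F\ge3$ if $m=5$.
\end{prop}
\pf If there were no special points, the connected set $K\cap\Sigma$ would have a single pair $(P,\g)$. By (\ref{deg}) all lines except $\g$ would pass through the vertex of $P$, and $\A$ would be reducible. So special points exist. Lemma \ref{cox} and the connectedness of $K\cap\Sigma$ give all the claims but the last one.

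Let $(P,\g)$ be a marked pair at a special point, and let $\tau=(1+\sqrt5)/2$. The products of $\g$ with the roots of $P$ are, up to signs, $1,\sqrt2,1,0$ in $B_3$ and $1,\tau,\tau,1,0$ in $H_3$. A braid move brings any $\b\in P$ next to $\g$. So the products $\sqrt2$ and $\tau$ give tiles belonging to $K$ in the planes $\langle\b,\g\rangle$. Apply (\ref{deg}) to the line $\b$ if $m=4$, and to the line $\g$ if $m=5$.\epf

\section{$\vee$-systems in dimension 3}

We first describe the exceptional configuration. Let $\pm b_0,\dots,\pm b_5$ be the vertices of a regular icosahedron. Let $R_{31}$ consist of the vectors
$$
b,\qquad \tau b-b',\qquad \tau(b-b'),
$$
where $b,b'$ run over the ordered pairs of adjacent vertices. They point along the 6 five-fold, 10 three-fold and 15 two-fold axes respectively. The corresponding arrangement of 31 lines is that of $(H_4,A_1)$.

\begin{prop}\label{pent}
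If some tile is a pentagon, then $R$ is linearly isomorphic to the root system $H_3$ or to $R_{31}$.
\end{prop}
\pf Let $K$ be a component of $K_5$, and consider the family of systems from Proposition \ref{family}. We use the following description of $H_3$. If $P$ is one of its six dihedral subsystems $I_2(5)$, then the roots of level 1 form a regular pentagon $Q$ with sides in $P$. The remaining roots, up to sign, are $\tau$ times the intersection points of the diagonals of $Q$. In particular, $P$ and $Q$ determine the system.

{\it Step 1.} Let two different systems of the family have a common pair $(P,\g)$. Write the roots of $P$ as unit vectors $e(\phi)$, where $\phi$ is a multiple of $36^\circ$. We may assume that
$$
Q-\g=\{0,\ e(0^\circ),\ \tau e(36^\circ),\ \tau e(72^\circ),\ e(108^\circ)\}.
$$
The second pentagon $Q'$ is obtained by a rotation about $\g$. For the angles $\pm36^\circ$, $\pm72^\circ$, $\pm144^\circ$ two sides at $\g$ make an angle of $36^\circ$. Their ends differ by $\tau^{-1}$ times a root of $P$, and together with another root of $P$ they have determinant $\pm\tau^{-1}$. For the angle $180^\circ$ the roots $\g-e(0^\circ)$, $\g+\tau e(72^\circ)$, $e(36^\circ)$ have determinant $\pm(\tau-1)$. Both cases contradict Theorem \ref{real}(iv). So the angle is $\pm108^\circ$, and $Q,Q'$ have a common side.

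We call two systems of type $H_3$ related in this way {\it neighbours}. A system $\Phi$ has 30 possible neighbours, permuted transitively by its reflection group $W$. So a pair of neighbours is unique up to a linear isomorphism.

{\it Step 2.} Let $b_1,\dots,b_5$ be the vertices adjacent to $b_0$, in cyclic order. The vectors
$$
\pm\tau(b_i-b_{i+1}),\qquad \pm(\tau b_i-b_{i+1}),\qquad \pm b_i\qquad(i\bmod5)
$$
form a system $\Phi_0$ of type $H_3$. Indeed, they are respectively $P$, $\pm Q$ and the roots of level $\pm\tau$ in the description above. Its other five dihedral subsystems $I_2(5)$ lie in the planes $\langle b_i,b_{i+1}\rangle$. Normalize the volume so that the simple roots of $\Phi_0$ have determinant $\pm1$. Then
$$
\det(b_2,b_3,b_4)=\tau^{-2}\det\bigl(\tau(b_2-b_3),\,b_3,\,\tau(b_4-b_3)\bigr)=\pm1 .
$$
Define $\Phi_1,\dots,\Phi_5\subset R_{31}$ in the same way from the other vertices. The systems $\Phi_0$ and $\Phi_1$ share the dihedral subsystem in $\langle b_3,b_4\rangle$ and the root $b_2$ of level $\pm1$. By the determinant argument of Step 1 they are either neighbours or related by one of the excluded rotations. Since they also share the root $b_5$, which has level $\pm1$ by symmetry, they are neighbours.

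Suppose that the family has more than one member. Then we may assume that it contains $\Phi_0$ and $\Phi_1$. We claim that $R\supset R_{31}$. All the vertices of the icosahedron are in $R$, and any adjacent $b,b'$ have determinant $\pm1$ with some third vertex. So their frieze entry is 1. If $\tau b-b'\in R$, then its entries with $b$ and $b'$ are 1 and $\tau$. As $\tau<2$, the three roots belong to a pentagonal tile. This tile also contains $\tau b'-b$ and $\tau(b-b')$. The vectors $\tau b-b'$ are the vertices of a dodecahedron, and passing to $b-\tau b'$ is a step along an edge. Some of them are in $R$, hence all are, and the claim follows.

{\it Step 3.} We show that $\Phi=\Phi_0$ has no neighbours in $R$ except $\Phi_1,\dots,\Phi_5$. Use coordinates in the simple roots of $\Phi$, with the simple reflections
$$
s_1:\ x_1\mapsto\tau x_2-x_1,\qquad s_2:\ x_2\mapsto\tau x_1+x_3-x_2,\qquad s_3:\ x_3\mapsto x_2-x_3 .
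$$
We can choose them so that $\Phi_1$ is attached along the side $(0,0,1),(0,1,1)$. Then $\Phi_1$ is the image of $\Phi$ under $x\mapsto x_3(0,1,2)-x$, and it is invariant under $s_2$. It contains the images $(-\tau,-\tau,1)$ and $\omega=(-1,0,\tau)$ of the roots $(\tau,\tau^2,1)$ and $(1,\tau,\tau)$. The vector $\omega$ lies on a five-fold axis of $W$, so its orbit consists of six opposite pairs. We have $s_1\omega=(1,0,\tau)$ and
$$
\det\bigl((1,0,\tau),\ (-\tau,-\tau,1),\ (\tau,1,0)\bigr)=\tau-1<1 .
$$
Hence $s_1\omega\notin R$, and by symmetry $s_2s_1\omega=(1,2\tau,\tau)\notin R$.

The rotation of order five about $b_0$ preserves $R_{31}$ and $\Phi$. It fixes one of the six pairs and permutes the others cyclically. Since $R_{31}$ contains $\omega$ and misses two of the pairs, the fixed pair is $\pm\omega$. Rotating the above determinant, we see that none of the other five pairs is in $R$. So a neighbour $w\Phi_1\subset R$, $w\in W$, must have $w\omega=\pm\omega$. These $w$ form a group of order 10 modulo $\pm1$, and it contains $s_2$. Thus there are at most five such neighbours, as required. The same holds for every $\Phi_j$, so the family is contained in $\{\Phi_0,\dots,\Phi_5\}$.

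{\it Step 4.} We have found a subset $R'\subset R$, equal to $H_3$ or $R_{31}$, which contains the family. Also $f_p\le1$ for all $p$. By (\ref{deg}) and Proposition \ref{family}, a line of $R\setminus R'$ would pass through at least three vertices with $f_p=1$. For $H_3$ these vertices are five-fold axes, and any two of them lie on a line of $R'$. For $R_{31}$ they are five-fold or two-fold axes, so two of the three are of the same kind. Two five-fold axes are orthogonal to a two-fold axis. Two two-fold axes are orthogonal to the axis of the product of their half-turns. In all cases the line is in $R'$. Hence $R=R'$.\epf

A simplicial arrangement is called {\it crystallographic} \cite{C} if its normals can be scaled so that every root is an integer combination of the simple roots of any chamber.

\begin{prop}\label{cryst}
If no tile is a pentagon, then the roots can be coloured in two colours so that the sides of triangular tiles join equal colours and the sides of quadrangular tiles join different ones. The arrangement of $R$ is crystallographic.
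\end{prop}
\pf By Proposition \ref{family} the tiles are triangles and quadrangles. If all are triangles, one colour suffices and the coefficients in (\ref{cross}) are integers.

Otherwise take a component $K$ of $K_4$. In a system of type $B_3$ the roots of level 1 over a tile $P$ form a square $Q$ with sides in $P$. The rational span of $Q$ contains a multiple of every root of the system. For two systems with a common pair $(P,\g)$, the squares differ by a rotation about $\g$ through a multiple of $45^\circ$. An odd multiple would give roots $\g+\b,\g+\b'$, where $\b,\b',\b''$ are consecutive in $P$. Their determinant with $\b''$ is $\pm(\sqrt2-1)$, contrary to Theorem \ref{real}(iv). So all systems of the family define the same rational structure. By (\ref{deg}) and the inequality $F>f_p$, any other line passes through two vertices of tiles of the family, so it is rational too.

Write each root as $\lambda_\a$ times a rational vector. The relation $\de+\de''=2\cos(\pi/m)\de'$ in a tile shows that along its sides the ratio of the $\lambda$'s is in $\Q$ for $m=3$, and in $\sqrt2\,\Q$ for $m=4$. By irreducibility the $\lambda_\a$ fall into two classes modulo $\Q^*$, and these are the colours.

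In particular, tiles of different shapes have no common side, so each dissection has tiles of one shape. The numbers $c_j$ are in $\Z$ for triangles. For quadrangles they are in $\sqrt2\,\Z$, and the colours in the plane alternate. After multiplying the roots of one colour by $\sqrt2$, all the coefficients in (\ref{cross}) become integers.\epf

\noindent{\bf Proof of Theorem \ref{t3}.} By Theorem \ref{real}(i) and Propositions \ref{pent}, \ref{cryst}, the arrangement of $\A$ is combinatorially equivalent to $H_3$, to $(H_4,A_1)$, or to an irreducible crystallographic arrangement. Cuntz and Heckenberger \cite{CH1} (see also \cite{C}) showed that there are 55 irreducible crystallographic root sets of rank 3, and that their arrangements are all in Gr\"unbaum's catalogue of simplicial arrangements. This catalogue also contains $H_3$ and $(H_4,A_1)$. By \cite[Section 12]{BPV}, an irreducible $\vee$-system whose arrangement has one of the combinatorial types of Gr\"unbaum's catalogue is in the list of \cite{SV}.\epf

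\section{$\vee$-systems in higher dimensions}

Let now $\A$ be irreducible and $n\ge4$. Every irreducible subsystem is contained in an irreducible subsystem of any larger dimension up to $n$. We say that a three-dimensional system has {\it type $H$} if it is $H_3$ or $(H_4,A_1)$. By Theorem \ref{t3} all the other irreducible ones have rational arrangements.

\begin{prop}\label{H4}
If $\A$ has a subsystem of type $H$, then $\A=H_4$.
\end{prop}
\pf Let first $n=4$, and let $\a$ be a root of a subsystem $\mathcal B$ of type $H$. The plane system $\mathcal B^\a$ has an irrational cross-ratio. It has 6 lines if $\mathcal B=H_3$ and at least 10 lines otherwise. It is a subsystem of $\A^\a$, which is irreducible by Lemma \ref{irr}. The vertices of $H_3$ have multiplicity at most 5 and those of $(H_4,A_1)$ at most 6. So $\A^\a=(H_4,A_1)$ and $\mathcal B=H_3$.

Every line of $(H_4,A_1)$ passes through a six-fold vertex, which has an irrational cross-ratio. Hence every multiple plane through $\a$ lies in a subsystem of type $H$, that is, in some $H_3$. By irreducibility this property spreads to all multiple planes. They are therefore dihedral root systems with roots of equal length. So $\pm\A$ is invariant under its reflections, and it is $H_4$.

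For $n\ge5$ we would get an irreducible subsystem of dimension 5 containing $H_4$. Its restriction along a root of $H_4$ is irreducible of dimension 4 and contains $(H_4,A_1)$, which we have just excluded.\epf

\begin{lemma}\label{glue}
Suppose that each multiple plane carries a function on its root lines with values in an abelian group, defined up to a constant. If on every irreducible three-dimensional subsystem these are the restrictions of one function, then the same is true on $\A$.
\end{lemma}
\pf The data prescribe a difference for any two non-orthogonal roots. Consider a cycle $\b_1,\dots,\b_l$ of independent roots, with all products non-positive and the products of consecutive roots negative. We show that the sum of the differences along it is zero. For $l=3$ this is the hypothesis. For $l>3$ the obtuse angle between $\b_1$ and $\b_2$ contains a root $\b$ in its interior. The cycle $\b,\b_3,\dots,\b_l$ is of the same kind. It differs from the given one by the triangles $(\b_l,\b_1,\b)$, $(\b_1,\b_2,\b)$, $(\b,\b_2,\b_3)$, to which the hypothesis applies. So the claim follows by induction.

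Thus the required function exists on the simple roots of each chamber, uniquely up to a constant. Across a wall $\a$, each other simple root $\b$ is replaced by a root of the plane $\langle\a,\b\rangle$, so the function extends to the next chamber. The compatibility of the new values, and the absence of monodromy around a face of codimension 2, involve only three simple roots at a time. They follow from the hypothesis if these roots span an irreducible subsystem, and are clear otherwise. So we obtain compatible functions on all chambers. The value on a wall does not change along its hyperplane, since around a face of codimension 2 it follows the function of the corresponding plane.\epf

\begin{prop}\label{weyl}
If $\A\ne H_4$, then its arrangement is a restriction of a Weyl arrangement.
\end{prop}
\pf Each multiple plane lies in an irreducible subsystem of dimension 3. So it has a dissection, which depends only on its differential $q$. By Proposition \ref{H4} these subsystems are rational systems from the list. Their matroids have a unique realization up to projective equivalence \cite[Theorem 5]{SV}. Hence in each of them the vectors $\de_\a$ are obtained from the roots by a linear map and rescalings.

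Apply Lemma \ref{glue} with the group $\R_{>0}\times\Z/2$ to these scale factors and to the colours of Proposition \ref{cryst}. We find that $\A$ can be rescaled so that every multiple plane is a frieze, and can be coloured accordingly. Multiplying one colour by $\sqrt2$ makes all the wall-crossings integral. So the arrangement is crystallographic. By the classification \cite{CH2}, every irreducible crystallographic arrangement of rank at least 4 is a restriction of a Weyl arrangement \cite[Section 3]{CL}.\epf

It remains to find all $\vee$-systems $\{\sqrt{m_\a}\,\a\}$ with a given arrangement of this kind. We call the arrangement {\it rigid} if the multiplicities $m_\a$ are unique up to a common factor.

The possible squared lengths of the roots form a convex set, and they determine the system \cite[Theorems 1.2 and 1.5]{BPV}. So an arrangement with an isolated $\vee$-system is rigid. By \cite[Theorem 6]{SV} this applies to
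$$
(E_7,A_1^2A_2),\quad (E_8,A_1A_4),\quad (E_8,A_1^2A_3),\quad (E_8,A_1A_2^2),\quad (E_8,A_1^3A_2).
$$
It also applies to $(E_6,A_1^3)$. Indeed, the only family with 10 covectors in Theorem \ref{t3} is $(AB_4(t),A_1)_2$. Its three four-fold vertices are not collinear, while those of $(E_6,A_1^3)$ are.

\begin{lemma}\label{rigid}
Let $(E_r,J)$ have dimension at least $4$. If its restrictions to three of its hyperplanes are rigid, then it is rigid.
\end{lemma}
\pf Let $\{\a\}$ be the Coxeter restriction and let $\{\sqrt{1+\mu_\a}\,\a\}$ be another $\vee$-system. The two canonical forms are proportional on each of the three hyperplanes. The factor is the same because the hyperplanes intersect, and we may take it to be 1. The difference of the forms is divisible by three linear functions, so $\sum\mu_\b\,\b\otimes\b=0$.

Let $\a$ be any root with rigid restriction. The two restricted systems coincide. So $\mu_\b=0$ if $\langle\a,\b\rangle$ is double. In a multiple plane $\Pi\ni\a$ the sum $\sum_{\b\in\Pi}\mu_\b\,\b\otimes\b$ is scalar and its form vanishes on the direction orthogonal to $\a$, so the sum is zero. Adding over the planes and using Lemma \ref{irr}, we get $\mu_\a=0$. Also, the number of roots in $\Pi$ with $\mu_\b\ne0$ is either zero or at least four. This settles all the planes with at most four roots.

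Restrictions of $A_k$ and $D_k$ to dimension 2 have at most four roots. So larger planes occur only in $(E_8,A_1^2A_2)$ and $(E_8,A_2^2)$, where they come from $E_6$. In the first case such a plane has five roots, of types $D_5$, $A_1A_4$ (twice) and $A_1A_2^2$ (twice). In the second it has three roots of type $A_5$ and three of type $A_1A_2^2$. In both cases all but at most three have rigid restrictions, and hence have $\mu=0$. So $\mu$ vanishes identically.\epf

\noindent{\bf Proof of Theorem \ref{tn}.} The table gives restrictions $(E_r,J)$, a type $J'\supset J$ of hyperplanes with rigid restriction $(E_r,J')$, and their number. The left half is dimension 4, and the right half is dimension 5. The group $E_7$ has two classes of parabolic subsystems $A_1^3$, and the table refers to the one whose restriction has 23 hyperplanes.
$$
\begin{array}{llr|llr}
(E_6,A_1^2)&A_1^3&6&(E_6,A_1)&A_1^2&15\\
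(E_7,A_1A_2)&A_1^2A_2&6&(E_7,A_1^2)&A_1^3&12\\
(E_7,A_1^3)&A_1^2A_2&12&(E_7,A_2)&A_1A_2&15\\
(E_8,A_4)&A_1A_4&10&(E_8,A_1^3)&A_1^4&12\\
(E_8,A_1A_3)&A_1^2A_3&6&(E_8,A_1A_2)&A_1^2A_2&15\\
(E_8,A_2^2)&A_1A_2^2&6&(E_8,A_3)&A_1A_3&20\\
(E_8,A_1^2A_2)&A_1^3A_2&6\\
(E_8,A_1^4)&A_1^3A_2&16
\end{array}
$$
For $J'=J\times A_1$ the hyperplanes come from roots orthogonal to $J$. In the two other cases, write $E_7$ or $E_8$ in a basis of orthogonal roots containing $J$. There are respectively three and four supports of the remaining roots which meet $J$ in one element, and each gives four hyperplanes.

By Lemma \ref{rigid} all these restrictions are rigid. The right half contains all the restrictions of dimension 5, so by induction the restrictions of larger dimension are rigid too.

The remaining arrangements are the classical ones, $F_4$, $(E_7,A_3)$ and $(E_6,A_2)$. Here $F_4$ also arises as $(E_8,D_4)$ and from the other class of $A_1^3$ in $E_7$. In each case we find the inner product from the double planes. We then use the fact that in a plane with three roots, (\ref{vee}) determines the ratios of the multiplicities from the inner product. In particular, for roots $s\pm d/2$ and $d$ with $s\perp d$, the first two multiplicities are equal. If they are 1, then
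\begin{equation}\label{iso}
m_d=2|s|^2/|d|^2-1/2 .
\end{equation}

For the roots $e_i-e_j$, the orthogonality of disjoint pairs gives $|e_i-e_j|^2=c_i^{-1}+c_j^{-1}$. Here $c_i>0$, since the angles in triple planes are acute. The triple planes then give $m_{ij}\sim c_ic_j$, which is $A_n(c)$.

For the roots $e_i\pm e_j$ together with some of the $e_i$, the same argument shows that the $e_i$ are orthogonal, say with $|e_i|^2=c_i^{-1}$. The multiplicities of $e_i\pm e_j$ can be normalized to be $c_ic_j$. The canonical form must be proportional to $\sum c_ix_i^2$, which gives $m_{e_i}=2c_i(c_i+\g)$. This is $B_n(\g;c)$.

For $F_4$, the double planes $\langle e_k,e_i\pm e_j\rangle$ and $\langle e_1-e_2,e_1+e_2+e_3+e_4\rangle$, and their images, force the standard inner product up to a factor. The triple planes make the multiplicity constant on the long roots and on the short roots. This is $F_4(t)$.

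The arrangement $(E_7,A_3)$ has the roots $e_i$, $e_i\pm e_j$ $(i,j\le3)$, $e_4$ and $\frac12(e_1\pm e_2\pm e_3\pm e_4)$. The double planes make the basis orthogonal, with squared lengths proportional to $1,1,1,k$. By (\ref{iso}) the multiplicities of the four kinds of roots are proportional to $(k+1)/2$, $(k-1)/4$, $(3-k)/2k$ and $1$. This is the family $AB_4$ in the form given in \cite{FV3}.

Finally, $(E_6,A_2)$ has the roots $u_i+v_j$, $u_i-u_j$, $v_i-v_j$. Its double planes are those of the forms
$$
\langle u_1-u_2,v_1-v_2\rangle,\qquad \langle u_1-u_2,u_3+v_1\rangle,\qquad \langle v_1-v_2,u_1+v_3\rangle,
$$
up to permutations of the $u$'s and of the $v$'s. They say exactly that the $u$'s and the $v$'s form equilateral triangles in orthogonal planes. Put $k=|v_1|^2/|u_1|^2$. All the other planes have three roots. Those like $\{u_1+v_1,u_2+v_2,u_3+v_3\}$ and the two planes $A_2$ are equilateral, and the rest are covered by (\ref{iso}). So (\ref{vee}) holds in all of them if and only if the multiplicities of the three kinds of roots are proportional to
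$$
1,\qquad \frac{2k-1}3,\qquad \frac{2-k}{3k}.
$$
They are positive for $1/2<k<2$. With these values $\sum m_\a\,\a\otimes\a$ equals $3(1+k)|u_1|^2$ times the identity on both planes, so we do get a $\vee$-system. The substitution $k=(4t^2+1)/(2t^2+2)$ turns it into (\ref{W}). The other systems in the theorem are known to be $\vee$-systems \cite{CV,FV1,FV2}.\epf

\section{Concluding remarks}

The family $W_4(t)$ is related to the known list in a simple way. Its restriction along $u_1-u_2$ is $(AB_4(t),A_1)_2$ in the notation of \cite{FV2}, and as $t\to0$ or $t\to\infty$ it degenerates to $D_4$.

Our results do not cover the complex $\vee$-systems of \cite{FV2}. Positivity is used in the rigidity theorem behind Proposition \ref{height}, and the construction of the normalized roots needs real chambers. The classification and the freeness conjecture remain open in the complex case.

It would also be interesting to finish the real case without the computer-assisted classification of crystallographic arrangements. The argument for pentagons in section 6 suggests doing this by gluing the subsystems $A_3$ along the curve $K_3$.

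\end{document}
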